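\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\proj}{\mathbb P}
\newcommand{\com}{\mathbb C}
\newcommand{\hodge}{\mathbb E}
\newcommand{\oh}{\mathcal O}
\newcommand{\cm}{\mathcal M}
\newcommand{\mbar}{\overline{\mathcal M}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\hc}{\widehat c}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Crit}{\operatorname{Crit}}
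\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\pagestyle{plain}
\title[Elliptic curves in Hermitian symmetric spaces]{The Enumerative Geometry of Elliptic Curves in Hermitian Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count elliptic curves of any class in any compact Hermitian symmetric space, in particular in any Grassmannian, that meet general translates of given subvarieties and are tangent to general hypersurfaces. This extends Vakil's count of elliptic curves meeting linear spaces in $\proj^n$. The numbers come from a recursion for the Chern--Schwartz--MacPherson class of the space of maps from smooth genus one curves. The recursion needs no enumerative input. When the incidence conditions leave a positive-dimensional family of curves, it gives the Euler characteristic of that family.
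\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In [V], Vakil gave recursions for the numbers of rational and elliptic curves in $\proj^n$ that meet general linear spaces and have prescribed contact with a hyperplane. He suggested that the results should extend to flag manifolds. For rational curves and incidence conditions this is a matter of computing Gromov--Witten invariants. For elliptic curves it is not, since the genus one invariants are not enumerative.

In this article we solve the genus one problem for every compact Hermitian symmetric space $X$. Such a space is a product of Grassmannians, quadrics, Lagrangian Grassmannians, spinor varieties, and copies of $E_6/P_1$ and $E_7/P_7$.

Let $\cm_{1,m}(X,\beta)\subset\mbar_{1,m}(X,\beta)$ be the open substack of stable maps with smooth domain, where $(\beta,m)\ne(0,0)$. Write $c_*$ for the Chern--Schwartz--MacPherson transformation, and put
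$$
\sE_m(X,\beta)=c_*\bigl(1_{\cm_{1,m}(X,\beta)}\bigr)\in A_*\bigl(\mbar_{1,m}(X,\beta)\bigr)_{\mathbb Q}.
$$
The top-dimensional part of $\sE_m(X,\beta)$ is the sum of the classes of the closures of the largest components of $\cm_{1,m}(X,\beta)$, taken with their reduced structure.

\begin{tm}\label{main}
For every compact Hermitian symmetric space $X$ and all $\beta$ and $m$, the recursions of Theorems \ref{rrec} and \ref{erec} determine $\sE_m(X,\beta)$. They reduce the integrals below to explicit finite sums of tautological integrals on the spaces $\mbar_{0,n}$ and $\mbar_{1,n}$.

Let $\Gamma_1,\dots,\Gamma_m$ be general translates of closed subvarieties of $X$.
\begin{enumerate}
\item[(a)] The stack of maps $f\in\cm_{1,m}(X,\beta)$ taking the $i$th marked point into $\Gamma_i$ for all $i$ has orbifold Euler characteristic
$$
\int\ \prod_{i=1}^m\ev_i^*\Bigl(\frac{c_*(1_{\Gamma_i})}{c(TX)}\Bigr)\cap\sE_m(X,\beta).
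$$
In particular, this is the number of such maps whenever that number is finite.
\item[(b)] Let $\Sigma_1,\dots,\Sigma_l$ be general members of very ample linear systems, with $l+\sum\operatorname{codim}\Gamma_i=\dim\cm_{1,m}(X,\beta)$. If $l>0$, assume that the general map in each component of this dimension is an immersion. Then the number of maps as in (a), together with a point of tangency with each $\Sigma_j$, is
$$
\int\ \prod_{i=1}^m\ev_i^*[\Gamma_i]\ \prod_{j=1}^l\pi_*\bigl(f^*\Sigma_j\cdot(f^*\Sigma_j+c_1(\omega_\pi))\bigr)\cap\sE_m(X,\beta),
$$
where $(\pi,f)$ is the universal map.
\end{enumerate}
Each solution is counted with weight $1/|\Aut|$.
\end{tm}

There is no lower bound on $\beta$, and $\cm_{1,m}(X,\beta)$ may be reducible or have more than the expected dimension. For $X=\Gr(r,n)$ the theorem counts elliptic scrolls of any degree and dimension in $\proj^{n-1}$ satisfying Schubert conditions. Even for $X=\proj^n$, part (a) goes beyond the finite case treated in [V].

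Getzler [G] counted elliptic curves in $\proj^3$ by correcting the Gromov--Witten invariants. The correction for $\proj^n$ is Zinger's comparison of standard and reduced invariants [Z]; see also [VZ], and [BNR] for contact conditions. For toric targets see [RSW] and the recent articles [CK] and [Ko]. For Grassmannians, rational surface scrolls were counted by Coskun [C]. Spaces of maps from an elliptic curve to a homogeneous space were studied by Brugui\`eres [Br] and by Pasquier and Perrin [PPe], who determine when many of them are irreducible. We know of no earlier count of elliptic curves in all classes on a general Grassmannian.

The new difficulty is that a map to $X$ can be obstructed although no component is contracted. For example, a cone over a plane cubic, glued along a ruling to a rational scroll, is a genus one stable map to $\Gr(2,5)$. Such maps form a family of exactly the expected dimension (Subsection \ref{examples}), and they are not removed by passing to reduced invariants.

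We do not resolve the space of stable maps. Instead we express the difference between $\sE_m(X,\beta)$ and its virtual counterpart by vanishing cycles on the dual obstruction cone. This mechanism comes from the theory of Milnor classes [PPr], [A], and from the work of Behrend [Be] and of Jiang and Thomas [JT]. The main step is to evaluate the vanishing cycles exactly (Proposition \ref{local}). They are supported on elliptic curves in smaller Hermitian symmetric spaces with rational tails attached. Section \ref{rational} computes the contribution of the tails, and Section \ref{elliptic} assembles the recursion.

Two things are not achieved. We do not treat the other flag manifolds (see Subsection \ref{other}), and we do not extend to $X$ the higher order contact conditions of [V].

\subsection{Notation and basic results}
All stacks are quasi-projective Deligne--Mumford stacks over $\com$, except for the stack of prestable curves. Chow groups have rational coefficients.

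\subsubsection{Chern--Schwartz--MacPherson classes}
The map $c_*$ sends the Euler obstruction $\Eu_V$ of a closed substack $V$ to its Chern--Mather class. It sends $1_M$ to $c(TM)\cap[M]$ if $M$ is smooth, and it commutes with pushforward along representable projective morphisms ([M]; see [O] for quotient stacks and group actions). By resolution of singularities, every constructible function is an integral combination of such pushforwards of the function $1$ from smooth stacks. This can be arranged equivariantly.

Classes equivariant for $\Aut(X)^\circ$ or its subgroups are read on the finite-dimensional approximations of [EG], and are divided by the total Chern class of the base. Their Chern classes are therefore nilpotent. If $Q'\subset Q$ is parabolic and $Q$ acts on $M$, identify $A^{Q'}_*(M)$ with $A_*^Q(Q/Q'\times M)$ and set
$$
\Ind_{Q'}^Q(\alpha)=\mathrm{pr}_{M*}\bigl(c(T_{Q/Q'})\cap\alpha\bigr).
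$$
Under $c_*$ this corresponds to integrating the translates of a function over $Q/Q'$ with respect to Euler characteristic.

We also use auxiliary tori that scale the fibers of a vector bundle $V\to M$, with equivariant parameters $\sigma$ or $\tau$. For an invariant constructible function $F$ on $V$, put
$$
\hc(F)=e(V)^{-1}\cap0^*c_*(F),
$$
with $e$ the equivariant Euler class. This is the localized class on $M$ whose pushforward along the zero section is $c_*(F)$, so it is compatible with proper pushforward. Suppose that $V$ has weight $\sigma$ and that $F$ vanishes on the zero section. Blowing up the zero section gives
\begin{equation}\label{pole}
\hc(F)=p_*\frac{c_*(F_{\proj})}{\sigma-H},
\end{equation}
where $F_\proj$ is the induced function on $p:\proj(V)\to M$ and $H=c_1(\oh(1))$. Thus $\hc(F)$ is a polynomial in $\sigma^{-1}$ without constant term. Twisting $V$ by a line bundle of class $\lambda$ replaces $\sigma$ by $\sigma+\lambda$.

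Given morphisms $Z\to Y^k\leftarrow R$ with $Y$ smooth, write $\alpha\star\gamma=\Delta^!(\alpha\times\gamma)$ for the refined product on $Z\times_{Y^k}R$. Suppose that a group acts on $R$, preserves a function $F'$, and is transitive on $Y^k$. Then for any $F$ on $Z$,
\begin{equation}\label{product}
c_*(F\cdot F')=c_*(F)\star\frac{c_*(F')}{c(TY^k)}.
\end{equation}
Indeed, by resolution we may assume that $Z$ and $R$ are smooth and $F=F'=1$. Then $R\to Y^k$ is smooth, and (\ref{product}) computes the Chern class of a smooth fiber product.

\subsubsection{Vanishing cycles}
Let $W$ be a holomorphic function on a manifold, and $F$ a constructible function. If $W(x)=0$, let $\varphi_WF(x)$ be $F(x)$ minus the Euler integral of $F$ over the Milnor fiber of $W$ at $x$. Put $\varphi_WF=0$ elsewhere. This operation is linear in $F$, commutes with smooth pullback, and is multiplicative for sums of functions in separate variables (the Thom--Sebastiani theorem [Ma]). If $W$ vanishes on its critical scheme, the Behrend function of that scheme is $(-1)^{\dim}\varphi_W1$, where $\dim$ is the dimension of the manifold [Be, \S1.2].

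\begin{lm}\label{virtual}
\begin{enumerate}
\item[(i)] Let a torus act on a smooth stack, and let $W$ be a regular function of nonzero weight $w$. Then $c_*(\varphi_W1)\equiv c_*(1)$ modulo $w+1$.
\item[(ii)] Let $M$ be the truncation of a quasi-smooth derived stack, of virtual dimension $n$ and with obstruction sheaf $\Ob$. Embed $Z=\operatorname{Spec}\operatorname{Sym}\Ob$ in a vector bundle of weight $\sigma$ by a surjection onto $\Ob$, and let $\nu_Z$ be its Behrend function. Then
$$
\hc\bigl((-1)^n\nu_Z\bigr)\big|_{\sigma=-1}=c(T^{\vir}M)\cap[M]^{\vir}.
$$
\end{enumerate}
\end{lm}

\begin{proof}
Suppose that a stack $Z$, embedded equivariantly in a smooth stack $A$, has an equivariant symmetric obstruction theory with obstruction sheaf $\Omega_Z\otimes\chi$, where $c_1(\chi)=w$. Write $\nu_Z=\sum n_V\Eu_V$. By [Be, Theorem 4.9 and Corollary 4.15], the obstruction cone in $\Omega_A\otimes\chi$ is the cycle $\sum(-1)^{\dim V}n_V[T_V^*A]$. Its intersection with the zero section is $[Z]^\vir$.

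On the Nash blow-up of $V$, with Nash bundle $\widetilde T$, the conormal variety becomes the kernel of $\Omega_A\to\widetilde T^\vee$. So $T^*_VA$ contributes $e(\widetilde T^\vee\otimes\chi)$, which equals $(-1)^{\dim V}c(\widetilde T)$ at $w=-1$. Hence
$$
[Z]^\vir\equiv c_*(\nu_Z)\pmod{w+1}.
$$

For (i), take $Z=\Crit W\subset A$. The virtual class pushes forward to $e(\Omega_A\otimes\chi)\equiv(-1)^{\dim A}c(TA)$.

For (ii), $Z$ is the truncation of the $(-1)$-shifted cotangent bundle. It has a symmetric obstruction theory of weight $\sigma$, with fixed locus $M$ and virtual normal bundle $-(T^\vir M)^\vee\otimes\chi$ [JT, \S\S2, 3.2]. By virtual localization [GP], $[Z]^\vir$ localizes to $e((T^\vir M)^\vee\otimes\chi)\cap[M]^\vir$. Now set $\sigma=-1$.
\end{proof}

The next lemma is a variant of an argument of Maulik given in [JT, \S5].

\begin{lm}\label{homog}
Let $W(u,v)$ be holomorphic in $u$ near $0$, and a weighted homogeneous polynomial of positive degree in $v$, all weights being positive. Let $F_1(u)$ and $F_2(v)$ be indicator functions of complements of unions of coordinate hyperplanes. Then
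$$
\varphi_W(F_1F_2)(0,0)=F_1(0)\,\varphi_{W(0,\cdot)}F_2(0).
$$
\end{lm}

\begin{proof}
Form the Milnor fiber in a neighborhood $|u|<\rho$, $\|v\|<\rho$, where $\|\cdot\|$ is a weighted homogeneous norm. Rescaling $v$ turns it into $\{|u|<\rho,\ \|v\|<R,\ W=1\}$ with $R$ large. By subanalytic triviality we may take $R=\infty$. Integrating first over $v$ gives the Euler integral over $|u|<\rho$ of
$$
g(u)=F_1(u)\int_{W(u,\cdot)=1}F_2\,d\chi .
$$
This function is complex analytically constructible, so its integral over a small open ball is $g(0)$. The same argument with $u$ absent identifies the integral in $g(0)$ with the integral of $F_2$ over the Milnor fiber of $W(0,\cdot)$.
\end{proof}

\subsubsection{The subvarieties $Y_a$}
Write $X=G/P$ with $G=\Aut(X)^\circ$ and base point $o$. Then $\fg=\fu\oplus\fl\oplus\fn$, where $\fl\oplus\fn$ is the Lie algebra of $P$, the subalgebra $\fl$ belongs to a Levi subgroup $L$, and $\fu,\fn$ are abelian. The Killing form identifies $T_y^*X$ with a subspace $\fn_y\subset\fg$, and $\fn_o=\fn$. Identify $\fu$ with the open cell $X^\circ=\exp(\fu)o$, and let $D=X\setminus X^\circ$.

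We recall the Peirce decomposition; see [RRS] and [L]. If $X$ is irreducible, let $\gamma_1,\dots,\gamma_r$ be the cascade of orthogonal long roots in $\fn$ that starts with the highest root. For $0\le a\le r$ put
$$
e_a=e_{\gamma_1}+\dots+e_{\gamma_a},\qquad h_a=\gamma_1^\vee+\dots+\gamma_a^\vee .
$$
For a product, $a$ is a vector with one entry for each factor, and vectors are compared entrywise.
\begin{enumerate}
\item[P1.] The $e_a$ represent the $L$-orbits in $\fn$, and lie in distinct $G$-orbits. The conjugates of $e_a$ are said to have {\em rank} $a$. The element $h_a$ is dominant. The parabolic subgroup $Q_a$ that it defines contains the centralizer of $e_a$.
\item[P2.] Under $h_a$ we have $\fn=\fn_0\oplus\fn_1\oplus\fn_2$ and $\fl=\fl_{-1}\oplus\fl_0\oplus\fl_1$. Let $\fu_i\subset\fu$ be dual to $\fn_i$. Then $[\fl_{-1},e_a]=\fn_1$, $[\fl_0,e_a]=\fn_2$ and $[\fl_1,e_a]=0$. The space $J_a=\fn_2$ is $Q_a$-invariant.
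\item[P3.] The orbit $Y_a=Q_ao$ is a Hermitian symmetric space with open cell $\fu_0$. It is fixed pointwise by the one-parameter group of $h_a$. The group generated by $\fu_0$ and $\fn_0$ is transitive on $Y_a$ and acts trivially on $J_a$.
\item[P4.] The elements of $J_a$ have ranks $b\le a$. Those of rank $b$ form one $Q_a$-orbit, which contains the set $J_b^\circ$ of elements of rank $b$ in $J_b$. The subvariety $Y_a\subset Y_b$ is the one associated with rank $a-b$ for the space $Y_b$. The corresponding space $J$ is the zero weight space of $h_b$ in $J_a$.
\end{enumerate}

For $\xi\in\fg$ put $Y_\xi=\{y:\xi\in\fn_y\}$. Then $Y_\xi=Y_a$ for $\xi\in J_a^\circ$. Indeed, if $e_a\in\fn_{go}$, then by P1 there is $l\in L$ such that $gl$ centralizes $e_a$, and so $go\in Q_ao$. The converse holds because $J_a\subset\fn$ is $Q_a$-invariant. Note that $Y_0=X$, and that $\dim Y_a<\dim X$ for $a\ne0$. Put $n_a=c_1(N_{Y_a/X})$.

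For $X=\Gr(r,n)$, the space $G/Q_a$ parametrizes flags $A\subset B\subset\com^n$ with $\dim A=\operatorname{codim}B=a$. Here
$$
Y_a=\{S:A\subset S\subset B\}\cong\Gr(r-a,n-2a),\qquad J_a=\operatorname{Hom}(\com^n/B,A).
$$

\subsection{The local structure of spaces of maps}
We describe a map by its principal parts along $D$. For $\proj^n$ this is close to the marking of a hyperplane section in [V] and to the local equations of [HL]. Let $K\subset\fu$ be the smooth cone of elements of rank one, that is, the union of the $L$-orbits of the long root vectors. Let $D^\circ$ be the union of the open orbits of $L\exp(\fu)$ in the components of $D$.

\begin{lm}\label{germs}
A germ $f(z)$ of a map to $X$ meets $D$ transversally at $z=0$, at a point of $D^\circ$, if and only if
$$
f(z)=v/z+(\text{holomorphic}),\qquad v\in K,
$$
in the coordinates $\fu$. The same holds for families of germs over any base.
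\end{lm}

\begin{proof}
The assertion is invariant under $L\exp(\fu)$. Fix a simple factor, and grade by the coroot of its highest root $\gamma$. Then $\fu_2=\com e_{-\gamma}$. Let $\ell(t)=\exp(e_{-\gamma}/t)o$, a line with $\ell(0)=s_\gamma o$. The map
$$
\com\times\fl_1\times\fu_0\to X,\qquad(t,l,c)\mapsto\exp(c)\exp(l)\ell(t)
$$
is \'etale at the origin, because $s_\gamma\fu=\com e_\gamma\oplus\fl_1\oplus\fu_0$. For $t\ne0$ its value is $v(l)/t+c$, where $v(l)=\exp(\operatorname{ad}l)e_{-\gamma}$. Hence $D=\{t=0\}$ in these coordinates, and $\ell(0)\in D^\circ$. A germ on which $t$ has a simple zero therefore has the stated form.

Conversely, $l\mapsto[l,e_{-\gamma}]$ is an isomorphism $\fl_1\to\fu_1$. So near $e_{-\gamma}$ the cone $K$ is given by $u_0=\kappa(u_1)/u_2$ for a quadratic map $\kappa$. The coordinates above are, up to this isomorphism,
$$
t=1/u_2,\qquad l=u_1/u_2,\qquad c=u_0-\kappa(u_1)/u_2 .
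$$
If $f$ has a simple pole with residue in $K$ near $e_{-\gamma}$, all three are holomorphic, and $t$ has a simple zero.
\end{proof}

A {\em tail} is a genus zero stable map with a distinguished marking $\bullet$. If $\xi\in\fn_{f(\bullet)}$, we call the tail {\em $\xi$-transverse} when its domain is smooth and $\langle\xi,df(T_\bullet)\rangle\ne0$. The {\em core} of a genus one nodal curve is its smallest connected subcurve of arithmetic genus one. We shall compute a function $\varphi$ in two situations.

{\em Situation (R).} Fix $a$. Consider the smooth stack parametrizing $k$ tails $f_i$ with $f_i(\bullet_i)\in Y_a$, tangent vectors $\zeta_i$ at the points $\bullet_i$, and an element $\xi\in J_a$. Let
$$
W=\sum_i\langle\xi,df_i(\zeta_i)\rangle ,
$$
let $F$ be the indicator function of the locus where all domains are smooth and all $\zeta_i\ne0$, and put $\varphi=\varphi_WF$.

{\em Situation (E).} Let $\mbar=\mbar_{1,m}(X,\beta)$, with Hodge bundle $\hodge$. Let $\iota_j:\mbar^{(j)}\to\mbar$ be the stack of stable maps with an unordered set of $j$ nodes chosen. It is obtained by base change from a smooth stack of prestable curves, and it has a quasi-smooth derived structure [STV] of virtual dimension $n-j$, where $n=c_1(X)\cdot\beta+m$. Since $\fg$ generates $TX$, its obstruction sheaf is a quotient of $\fg\otimes\hodge^\vee$. So its dual obstruction cone $Z_j$ lies in $\fg\otimes\hodge$. Put
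\begin{equation}\label{phiE}
\varphi=\sum_j(-1)^j\iota_{j*}\bigl((-1)^{n-j}\nu_{Z_j}\bigr).
\end{equation}
We trivialize $\hodge$ locally. By Serre duality, a point $(f,\xi)$ in the support of $\varphi$ has $\xi\in\fn_y$ for all $y$ in the image of the core.

\subsubsection{Charts}
In either situation we may translate so that $\xi=e_b$, and in (E) so that $o$ is in the image of the core. The group $\exp\fn$ fixes $o$ and $\fn$, and preserves $Y_a$ and $Y_b$. Its translates of $D$ are dense among all translates. By [Kl] we may therefore assume that the curves meet $D$ only transversally, at nonspecial points $p_j$ mapping to $D^\circ$.

Let $S$ be a smooth versal deformation space of the domains with the $p_j$ marked. Let $\zeta_e$ be the parameters smoothing the nodes, and $z_j$ a local coordinate at $p_j$. In (E), let $\omega$ generate $\hodge$. In (R), let $\omega$ be the differential on the $i$th curve whose only pole is a double pole at $\bullet_i$, with $\operatorname{Res}_{\bullet_i}(g\omega)=-\zeta_i(g)$. Put
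$$
\alpha_j=(\omega/dz_j)(p_j),\qquad \mu=\sum_j\alpha_jv_j\quad(v_j\in K).
$$

By Lemma \ref{germs}, a nearby map is determined by a point of $S$, the residues $v_j$, and a constant of integration on each curve. In (R) these data are free, apart from the conditions $f_i(\bullet_i)\in Y_a$ on the constants. They give a smooth chart, on which $W=\langle\xi,\mu\rangle$ by the residue theorem.

In (E) the data are subject to the single equation $\mu=0$. So
$$
\{\mu=0\}\subset S\times\textstyle\prod_jK\times\fu
$$
is a smooth chart of $\mbar$. Lemma \ref{germs} also gives an exact sequence
\begin{equation}\label{seq}
0\to\fu\otimes\oh_C\to f^*TX(-\log D)\to\bigoplus_jT_{v_j}K\to0 .
\end{equation}
Local extensions of $f$ over a square-zero thickening are obtained by lifting the $v_j$. Their failure to glue is the class of the principal parts in $\fu\otimes H^1(\oh_C)$, which is the variation of $\mu$. Thus the obstruction sheaf is the cokernel of $d\mu$, as a quotient of $\fu\otimes\hodge^\vee$. The dual obstruction cone is therefore $\Crit W$, where $W=\langle\xi,\mu\rangle$ and $\xi\in\fu^*=\fn$. The same holds on each stratum of $S$. By inclusion--exclusion, (\ref{phiE}) pulls back to $\varphi_WF$, where $F$ is the indicator function of $\{\text{all }\zeta_e\ne0\}$.

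We need the orders of vanishing of $\omega$, which are standard (compare [HL]). Consider the nodes $e$ that do not lie within the core. The zero divisor of $\omega$ on the total space of the deformation is the sum, over these $e$, of the part of the curve over $\{\zeta_e=0\}$ lying beyond $e$. Here ``beyond'' means away from the core or from $\bullet_i$, and in (R) we first divide $\omega$ by $\zeta_i$. To check this at a general point of $\{\zeta_e=0\}$, substitute $y=\zeta_e/x$ in $dy$.

For a component $R$, let $m_R$ be the product of the $\zeta_e$ over the nodes separating $R$ from the core or from $\bullet_i$, multiplied by $\zeta_i$ in (R). Then $\alpha_j$ is a unit times $m_R$ for $p_j\in R$. We rescale the $z_j$ so that $\alpha_j=m_R$. If $R$ is not in the core, then $\omega/m_R$ restricts on $R$ to a nonzero differential whose only pole is a double pole at the inward special point of $R$ (a node or $\bullet_i$).

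\subsubsection{The vanishing cycles}

\begin{pr}\label{local}
Let $\xi$ have rank $b$, and put $Y=Y_\xi$. The function $\varphi$ is nonzero precisely at the following points.
\begin{enumerate}
\item[(E)] The curve consists of a smooth genus one component mapping into $Y$, with $\xi$-transverse tails attached.
\item[(R)] There is a subset $I\subset\{1,\dots,k\}$ with the following properties. For $i\notin I$, the tail $f_i$ is $\xi$-transverse and $\zeta_i=0$. For $i\in I$, we have $\zeta_i\ne0$, and $f_i$ consists of a component through $\bullet_i$ mapping into $Y$, with $\xi$-transverse tails attached. Finally,
$$
\sum_{i\in I}\langle\eta,df_i(\zeta_i)\rangle=0\quad\text{for all }\eta\in J_a .
$$
\end{enumerate}
At such a point $\varphi=(-1)^{r+c_1(N_{Y/X})\cdot\beta_0}$, where $r$ is the total number of $\xi$-transverse tails and $\beta_0$ is the class of the part mapping into $Y$.
\end{pr}

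\begin{proof}
Write $e=e_b$, and use the grading by $h_b$.

{\em Step 1: A slice.} In (E) the group $L$ acts on the chart and on $\xi$, preserving $W$ and $F$. In (R) the centralizer of $h_a$ in $L$ does so. Put $\fs=\fn_0$ in (E) and $\fs=J_a\cap\fn_0$ in (R). By P2, $e+\fs$ is transversal to the orbit of $e$. Since $\varphi$ commutes with smooth pullback, we may restrict to $\xi=e+\eta$ with $\eta\in\fs$.

{\em Step 2: The part of the curve in $Y$.} We have $T_vK=[\fl,v]$. The linear form $e$ vanishes on this space if and only if $v\perp[\fl,e]$, that is, $v\in\fu_0$. A connected subcurve through a point of $Y\cap X^\circ$ maps into $Y$ if and only if all its residues lie in $\fu_0$, for its projection to $\fu/\fu_0$ then has no poles.

If $\alpha_j\ne0$ and $v_j\notin\fu_0$ for some $j$, then $W$ is submersive in $v_j$, and $\varphi=0$. We may therefore assume in (E) that the core maps into $Y$. In (R) we may assume that the component through $\bullet_i$ maps into $Y$ whenever $\zeta_i\ne0$.

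Let $C_Y$ be the union of the components that map into $Y$ and are joined to the core, or to some $\bullet_i$, by a chain of such components. Call a component $R\not\subset C_Y$ a {\em frontier} component if it meets $C_Y$ or contains some $\bullet_i$. Let $\zeta_R$ be the parameter of its inward node, or the vector $\zeta_i$, as the case may be. Then $\zeta_R=0$ at our point.

{\em Step 3: Frontier components.} The terms of $W$ coming from poles on or beyond a frontier component $R$ add up to $m_Rw_R$, with $w_R$ holomorphic. By the description of $\omega/m_R$ and the residue theorem, the value of $w_R$ at our point is a nonzero multiple of $\langle e,df(\partial)\rangle$, where $\partial$ is a tangent vector to $R$ at its inward special point. Since $R$ does not map into $Y$, it has a residue $v_j\notin\fu_0$, and $w_R$ is submersive in $v_j$. We may thus use $w_R$ in place of one of the coordinates of $v_j$.

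{\em Step 4: Poles on $C_Y$.} Let $v\in K\cap\fu_0$. The one-parameter group of $-h_b$ fixes $v$, and acts on $T_vK=[\fl,v]$ with weights $0$ and $1$. Choose equivariant coordinates $(\bar v,y)$ on $K$ near $v$, with $\bar v\in K\cap\fu_0$ and $y$ of weight $1$. By homogeneity,
$$
\langle e+\eta,\,\cdot\,\rangle=q(y)+\langle\eta,\bar v\rangle ,
$$
where $q$ is a quadratic form with coefficients depending on $\bar v$.

The form $q$ is nondegenerate. Indeed, the $y$-directions are $[\fl_{-1},v]\subset\fu_1$, and the Hessian on $[l,v]$ and $[l',v]$ is $-\langle[l,e],[l',v]\rangle$. Here $[l,e]$ runs through $\fn_1$, which is dual to $\fu_1$.

{\em Step 5: Evaluation.} We have reached the normal form
$$
W=\sum_{p_j\in C_Y}\alpha_j\bigl(q_j(y_j)+\langle\eta,\bar v_j\rangle\bigr)+\sum_{R\text{ frontier}}m_Rw_R .
$$
The $\alpha_j$ here do not involve the $\zeta_R$, and each $m_R$ is $\zeta_R$ times a monomial in parameters of $C_Y$. So $W$ is homogeneous of degree $2$ in $(y_j,\eta,\zeta_R)$, with weights $(1,2,2)$. Apply Lemma \ref{homog}, with all other variables as parameters.

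The factor $F_1(0)$ vanishes unless every node is the inward node of a frontier component and, in (R), $\zeta_i\ne0$ whenever $\bullet_i\in C_Y$. Assume that these conditions hold. Then $C_Y$ is smooth, the frontier components are smooth tails, and the $\alpha_j$ and $m_R/\zeta_R$ above are units. By Thom--Sebastiani, $\varphi$ is the product of the following factors.
\begin{itemize}
\item Each $q_j$ gives $(-1)^{\rho_j}$, where $\rho_j$ is its rank.
\item Each $\zeta_R\in\com^*$ gives $-1$ if $w_R\ne0$, and $0$ if $w_R=0$.
\item The variable $\eta$ gives $1$ if $\sum_{p_j\in C_Y}\alpha_jv_j$ is annihilated by $\fs$, and $0$ otherwise.
\end{itemize}
In (E) the last condition follows from $\mu=0$. In (R) it is the displayed condition of the proposition, by the residue theorem and because $\fn_1\oplus\fn_2$ annihilates $\fu_0$.

It remains to find the sign. Restrict (\ref{seq}) to $C_Y$ and take the part on which $h_b$ acts nontrivially. This gives
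$$
0\to(\fu_1\oplus\fu_2)\otimes\oh\to f^*N_{Y/X}\to\bigoplus_j\com^{\rho_j}\to0 ,
$$
so $\sum\rho_j=c_1(N_{Y/X})\cdot\beta_0$.
\end{proof}

\section{Rational Tails}\label{rational}

By Proposition \ref{local}, we need the class of the locus of $\xi$-transverse tails as $\xi$ varies in $J_a^\circ$. We find it together with a companion class. Their sum is computed by Lemma \ref{virtual}(i), and they can be separated because they have different poles.

\subsection{Notation and summary}
A {\em type} is a list $t=((\beta_1,S_1),\dots,(\beta_k,S_k))$, with $k\ge0$, of effective curve classes and disjoint finite sets. We require $\beta_i\ne0$ or $|S_i|\ge2$ for each $i$. Put
$$
R_{a,t}=\prod_{i=1}^k\bigl\{f_i\in\mbar_{0,S_i\sqcup\{\bullet_i\}}(X,\beta_i):f_i(\bullet_i)\in Y_a\bigr\}.
$$
This stack is smooth over $Y_a^k$, and its boundary $\partial$ is a normal crossings divisor. Let $T_i$ be the tangent line at $\bullet_i$, and $\psi_i=-c_1(T_i)$. Give $J_a$ weight $\sigma$ and the $T_i$ weight $\tau$.

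We define three $Q_a$-equivariant classes on $R_{a,t}$.
\begin{itemize}
\item $\sA_{a,t}(\sigma)=(-1)^k\,\hc(F_A)/c(TY_a^k)$. Here $F_A$ is the indicator function of the locus in $J_a\times R_{a,t}$ where $\xi\in J_a^\circ$ and all $k$ tails are $\xi$-transverse.
\item $\sB_{a,t}(\tau)=\hc(F_B)/c(TY_a^k)$. Here $F_B$ is the indicator function of the locus in $\bigoplus T_i$ where all domains are smooth, all $\zeta_i\ne0$, and $\sum\langle\eta,df_i(\zeta_i)\rangle=0$ for all $\eta\in J_a$.
\item With $\epsilon$ running over the Chern roots of $J_a$,
\begin{equation}\label{Vdef}
\sV_{a,t}=\prod_{\epsilon}\frac{1+\sigma+\epsilon}{\sigma+\epsilon}\ \prod_{i=1}^k\frac1{\tau-\psi_i}\cdot\frac{c(TR_{a,t}(-\log\partial))}{c(TY_a^k)}\cap[R_{a,t}].
\end{equation}
\end{itemize}
Thus $\sB_{a,\emptyset}=\sA_{0,\emptyset}=1$, and $\sA_{0,t}=0$ for $k\ge1$. A superscript, as in $\sB^{Y}$, indicates that $X$ is replaced by $Y$.

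Let $b\le a$. A {\em $b$-cutting} of $t$ consists of a subset $I\subset\{1,\dots,k\}$ and, for each $i\in I$, the following data: an effective class $\beta_i^0$ on $Y_b$, a subset $S_i^0\subset S_i$, and a type of some length $r_i\ge0$. The classes of this type must add up to $\beta_i-\beta_i^0$, and its sets must partition $S_i\setminus S_i^0$. We require that
$$
t^0=\bigl((\beta_i^0,\ S_i^0\sqcup\{1,\dots,r_i\})\bigr)_{i\in I}
$$
be a type for $Y_b$. Let $t'$ be the type formed by the $\sum r_i$ new pairs and the pairs $(\beta_i,S_i)$ with $i\notin I$.

Attach the new tails at the new markings, and require $f_i(\bullet_i)\in Y_a$ for $i\notin I$. By P4 this defines a finite representable morphism
$$
\gl:\Bigl(R^{Y_b}_{a-b,t^0}\times\prod_{i\notin I}Y_a\Bigr)\times_{Y_b^{k'}}R_{b,t'}\longrightarrow R_{a,t},
$$
where $k'$ is the length of $t'$.

\subsection{Recursive formulas}

\begin{tm}\label{rrec}
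After the substitution $\tau=-1-\sigma$,
\begin{multline}\label{rformula}
\sV_{a,t}=\sum_{b\le a}\ \sum_{b\text{-cuttings}}\frac{(-1)^{n_b\cdot\sum\beta_i^0}}{\prod r_i!}\\
\cdot\Ind_{Q_a\cap Q_b}^{Q_a}\gl_*\Bigl(\Bigl(\sB^{Y_b}_{a-b,t^0}(\tau)\times\prod_{i\notin I}[Y_a]\Bigr)\star\sA_{b,t'}(\sigma)\Bigr).
\end{multline}
These equations determine all the classes $\sA$ and $\sB$. Explicitly, let $a\ne0$. Subtract from $\sV_{a,t}$ all terms except those with $b=0$ and the one with $b=a$, $I=\emptyset$. The principal part of the result at $\sigma=0$ is $\sA_{a,t}$. If $k\ge1$, its principal part at $\tau=0$ is $\sB_{a,t}$.
\end{tm}

\begin{proof}
Work in Situation (R), on $J_a\times\bigoplus T_i$ over $R_{a,t}$. The function $F$ is the indicator function of the complement of a normal crossings divisor. So $\hc(F)/c(TY_a^k)=\sV_{a,t}$. Moreover $F$ is the alternating sum of the pushforwards of $1$ from the normalized strata of this divisor, and $W$ has weight $\sigma+\tau$. Applying Lemma \ref{virtual}(i) to each stratum gives
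$$
\hc(F)=\hc(\varphi)\quad\text{when }\sigma+\tau=-1 .
$$

Now split $\varphi$ according to the rank $b$ of $\xi$. By P1 and P4, the projective morphism $Q_a\times^{Q_a\cap Q_b}J_b\to J_a$ maps $Q_a\times^{Q_a\cap Q_b}J_b^\circ$ bijectively onto the elements of rank $b$.

For $\xi\in J_b^\circ$, Proposition \ref{local} describes the support of $\varphi$ by $b$-cuttings. The components in $Y_b$, with their vectors $\zeta_i$, satisfy exactly the conditions defining $\sB^{Y_b}_{a-b,t^0}$. The remaining components satisfy exactly those defining $\sA_{b,t'}$. Each point of the support has $\prod r_i!$ preimages, one for each ordering of the attached tails. The sign $(-1)^r$ of the proposition is included in $\sA$.

By P3, the function $F_A$ for $(b,t')$ is invariant under a group that is transitive on $Y_b^{k'}$. So (\ref{product}) applies, and pushing forward gives (\ref{rformula}).

For $a=0$ we have $\sB_{0,t}=\sV_{0,t}$. Let $a\ne0$. The only nonzero term with $b=0$ is $\sB_{a,t}$, and the term with $b=a$, $I=\emptyset$ is $\sA_{a,t}$. By (\ref{pole}), $\sA_{a,t}$ is a polynomial in $\sigma^{-1}$ without constant term. For $k\ge1$ the same holds for $\sB_{a,t}$ and $\tau^{-1}$. So partial fractions recover both from their sum.

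Finally, the other terms are known by induction, first on $\dim X$, then on $a$, and then on
$$
\|t\|=\sum_i(2\deg\beta_i+|S_i|-1),
$$
with degrees taken with respect to an ample class. Indeed, every class $\sB$ in those terms belongs to a space $Y_b$ of smaller dimension. Every class $\sA_{b,t'}$ has either $b<a$, or $b=a$ and $I\ne\emptyset$. In the second case $\|t\|-\|t'\|=\|t^0\|>0$.
\end{proof}

\subsection{Example: Lines on a quadric threefold}
Let $X$ be a quadric threefold and $a=1$. Then $Y_1$ is a line, $\dim J_1=1$, and $n_1$ has degree $1$. Let $t$ consist of one line with no further markings. Forget the group action and restrict to a point of $Y_1$. The lines through this point form a conic, with point class $p$, and $\psi=2p$. So
$$
\sV=\frac{1+\sigma}{\sigma}\cdot\frac{1+2p}{\tau-2p}=-\frac{1+2p}{\sigma}-\frac{2p}{\sigma\tau}.
$$
There is one other cutting, in which the tail is $Y_1$ itself. It contributes $-p/(\sigma\tau)$. As $\sigma+\tau=-1$, we find
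$$
\sA+\sB=-\frac{1+p}{\sigma}+\frac p\tau .
$$
This agrees with the definitions. The form $\xi$ vanishes at just one point of the conic, and the complement of that point has class $1+p$.

\section{Elliptic Curves}\label{elliptic}

\subsection{Notation and summary}
The virtual counterpart of $\sE_m(X,\beta)$ is
$$
\sW_m(X,\beta)=\sum_{j\ge0}(-1)^j\iota_{j*}\Bigl(c\bigl(T^\vir\mbar^{(j)}\bigr)\cap\bigl[\mbar^{(j)}\bigr]^\vir\Bigr).
$$
Its top-dimensional part is the usual virtual class. We regard $\sE_m$ and $\sW_m$ as $G$-equivariant classes, and allow a finite set of markings in place of $m$. Put $\lambda=c_1(\hodge)$.

An {\em $a$-decomposition} of $(\beta,m)$ consists of an effective class $\beta_0$ on $Y_a$, a set $S_0$, and a type $t$ of some length $k\ge0$, such that
$$
\beta=\beta_0+\dots+\beta_k,\qquad\{1,\dots,m\}=S_0\sqcup\dots\sqcup S_k .
$$
Put $S_0^+=S_0\sqcup\{\bullet_1,\dots,\bullet_k\}$. Attaching the tails gives a finite representable morphism
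$$
\gl:\mbar_{1,S_0^+}(Y_a,\beta_0)\times_{Y_a^k}R_{a,t}\longrightarrow\mbar_{1,m}(X,\beta).
$$

\subsection{Recursive formulas}

\begin{tm}\label{erec}
For every $X$, $\beta$ and $m$,
\begin{multline*}
\sE_m(X,\beta)=\sW_m(X,\beta)\\
-\sum_{a\ne0}\ \sum_{a\text{-decompositions}}\frac{(-1)^{n_a\cdot\beta_0}}{k!}\,
\Ind_{Q_a}^G\gl_*\Bigl(\sE_{S_0^+}(Y_a,\beta_0)\star\sA_{a,t}(\lambda-1)\Bigr).
\end{multline*}
\end{tm}

\begin{proof}
Work in Situation (E). Applying Lemma \ref{virtual}(ii) to each $\mbar^{(j)}$, we obtain
$$
\sW_m(X,\beta)=\hc(\varphi)\big|_{\sigma=-1}.
$$
Split $\varphi$ according to the rank $a$ of $\xi$, using Proposition \ref{local}. For $\xi=0$ there are no $\xi$-transverse tails. So on the zero section $\varphi$ is the indicator function of $\cm_{1,m}(X,\beta)$, and it contributes $\sE_m(X,\beta)$.

Let $a\ne0$. The projective morphism $G\times^{Q_a}J_a\to\fg$ maps $G\times^{Q_a}J_a^\circ$ bijectively onto the elements of rank $a$. For $\xi\in J_a^\circ\otimes\hodge$, the proposition says that $\varphi$ is the sum, over all $a$-decompositions, of the functions
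$$
\frac{(-1)^{k+n_a\cdot\beta_0}}{k!}\ \gl_*\bigl(1_{\cm_{1,S_0^+}(Y_a,\beta_0)}\cdot F_A\bigr).
$$
The factor $k!$ accounts for the orderings of the tails. The Hodge bundle is pulled back from the genus one factor, and twisting $J_a$ by it replaces $\sigma$ by $\sigma+\lambda$. Now apply (\ref{product}), push forward, and set $\sigma=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sum in Theorem \ref{erec} is finite, and $\dim Y_a<\dim X$ for $a\ne0$. So Theorems \ref{rrec} and \ref{erec} determine $\sE_m(X,\beta)$ by induction.

Unwinding them expresses $\sE_m(X,\beta)$ as a finite sum of pushforwards. Each comes from a fiber product, over a tower of flag bundles, of spaces of stable maps to the spaces $Y$, at most one of which has genus one. The class pushed forward is the virtual class, capped with an explicit polynomial in $\psi$, $\lambda$, and the Chern classes of homogeneous bundles and virtual tangent bundles. A maximal torus of $G$ has finitely many fixed points and invariant curves on each $Y$. So virtual localization [GP] writes the required integrals as finite sums over graphs of tautological integrals on $\mbar_{0,n}$ and $\mbar_{1,n}$.

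For (a), write $1_{\cm_{1,m}(X,\beta)}$ as a combination of pushforwards from smooth proper stacks $\widetilde M$. Write each $1_{\Gamma_i}$ likewise, using smooth projective varieties $\widetilde\Gamma_i$. By [Kl], for general translates the fiber product $\widetilde M\times_{X^m}\prod\widetilde\Gamma_i$ is smooth of the expected dimension. Its tangent bundle has class $T\widetilde M+\sum T\widetilde\Gamma_i-TX^m$. By the Gauss--Bonnet theorem for stacks [Be, \S1.3], its orbifold Euler characteristic is the degree of the total Chern class of this bundle. Summing gives (a).

For (b), only the top-dimensional part of $\sE_m(X,\beta)$ contributes. The first jet of an equation of $\Sigma=\Sigma_j$ is a section of a rank two bundle on the universal curve. This bundle is an extension of $f^*\oh(\Sigma)$ by $f^*\oh(\Sigma)\otimes\omega_\pi$, so its Euler class is $f^*\Sigma\cdot(f^*\Sigma+c_1(\omega_\pi))$.

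On any given stable map, the section has no zero for general $\Sigma$. Indeed, $\Sigma$ need only avoid the finitely many images of nodes, contracted components and ramification points, and be transversal to the image curve. So each tangency condition lowers the dimension of any given closed substack of $\mbar_{1,m}(X,\beta)$. Together with [Kl], this shows that all solutions lie in a prescribed dense open subset of the union of the largest components. We may choose this subset so that its reduced structure is smooth and, if $l>0$, its maps are immersions from smooth curves. There the linear system generates the jet bundle. By the theorems of Bertini and Kleiman the conditions are therefore transversal, and the integral counts the solutions.
\end{proof}

\subsection{Examples}\label{examples}

\subsubsection{Elliptic space curves}
As a check, take $X=\proj^3$, and impose $m$ general points and lines so that the numbers $N_0$ of rational curves and $N_1$ of elliptic curves of degree $d$ are finite. The only nonzero rank is $a=1$. Here $Y_1$ is a point, $G/Q_1=\proj(T^*X)$, and $J_1=\oh(-1)$; put $H=c_1(\oh(1))$.

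No reducible rational curve satisfies the conditions, and no two marked points have the same image. So only decompositions with $k=1$ and $|S_0|\le1$ contribute.

Let $S_0=\emptyset$. The point $\bullet$ moves on one of the $N_0$ rational curves. If $p$ is the class of a point on it, then $\psi=(m-2)p$, and the logarithmic tangent bundle of $\mbar_{0,m+1}(X,d)$ has Chern class $1+(2-m)p$. There are $m$ further cuttings, in which $\bullet$ collides with a marking. Theorem \ref{rrec} gives
\begin{align*}
c(TX)\,\sA&=-\frac1{\sigma-H}\Bigl(\frac{1+(2-m)p}{1+H+(m-2)p}+\frac{mp}{(1+H)^2}\Bigr)\\
&=-\frac{1+(2-m)p}{(\sigma-H)(1+H-2p)}.
\end{align*}
On $\mbar_{1,1}$ we have $\sE=1-2\lambda$ and $\int\lambda=1/24$. Integrating $\sE/(\lambda-1-H)$ therefore gives $(1+2H)/(24(1+H)^2)$. The tangent bundle of $G/Q_1$ relative to $X$ has Chern class $(1+H)^3-4dp(1+H)^2$. So each rational curve contributes
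$$
-\frac1{24}\int(1+2H)\Bigl(1+(2-m)p-\frac{(4d-2)p}{1+H}\Bigr)=-\frac{2d-1}{12}.
$$
For $|S_0|=1$ the same computation gives a multiple of $\int_{\proj^2}(1+2H)=0$. Hence
$$
N_1=\mathrm{GW}_1+\frac{2d-1}{12}N_0 ,
$$
which is the formula of [G]. For cubics meeting $12$ lines, $\mathrm{GW}_1=-31900$ and $N_0=80160$. This gives the $1500$ elliptic cubics of [V].

\subsubsection{Elliptic scrolls in $\proj^4$}
Let $X=\Gr(2,5)$, $m=0$ and $d\ge5$. For $a=1$ we have $Y_1=\proj^2$ and $\dim G/Q_1=7$. Curves in $Y_1$ are cones with vertex at a point, lying in a hyperplane through that point.

Take $\beta_0$ of degree $3$ and one tail of degree $d-3$. The corresponding term of the sum in Theorem \ref{erec} is supported on a locus of dimension
$$
7+9+1+\bigl(5(d-3)-2\bigr)=5d ,
$$
which is the expected dimension. The class $n_1$ has degree $2$, and the leading term of $\sA$ is $-1/\sigma$. So the leading part of this term is the fundamental class of the locus, with coefficient $+1$. Thus the recursion subtracts the unions of a cubic cone and a rational scroll. Terms of this kind do not arise for $\proj^n$, where $Y_1$ is a point.

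\subsection{Other homogeneous spaces}\label{other}
Lemma \ref{virtual} applies to every $G/P$, and the dual obstruction cone still consists of curves whose cores lie in the varieties $Y_\xi$. In general these are Springer fibers, which can be singular and reducible. Our proof of Proposition \ref{local} uses that $Y_\xi$ is homogeneous and is fixed pointwise by a one-parameter group that rescales $\xi$. This fails for full flag manifolds, and we have no formula there.

\end{document}
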